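\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\E}{{\mathbb E}}
\newcommand{\X}{{\mathbb X}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\sym}{\operatorname{sym}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Size and frequency of large Fourier coefficients]{The size and frequency of large Fourier coefficients of half-integer weight modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be any non-zero cusp form of half-integer weight in the plus space. We show that the Fourier coefficients of $g$ are non-zero for at least $X/(\log X)^{3-2\sqrt2+\epsilon}$ fundamental discriminants of size $X$, and that, when normalized, they get as large as $\exp((1/\sqrt2-\epsilon)\sqrt{\log X/\log\log X})$. For a range of exponents $v$ we also determine, up to a factor $(\log X)^{o(1)}$, how often they exceed $(\log X)^v$ along discriminants divisible by $8$. All the results are unconditional.
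\end{abstract}

\maketitle

\section{Introduction}

Fix a positive integer $k$, and write $S_{k+\frac12}^+$ for Kohnen's plus space \cite{K1}. It consists of the cusp forms
\begin{equation}\label{1.1}
g(z)=\sum_{n=1}^\infty c(n)e^{2\pi inz}
\end{equation}
of weight $k+\frac12$ on $\Gamma_0(4)$ whose coefficients are supported on $(-1)^kn\equiv0,1\pmod 4$. We study $c(|D|)$ as $D$ runs over the fundamental discriminants with $(-1)^kD>0$. In mean square these numbers have size $|D|^{\frac k2-\frac14}$. We ask how many of them are non-zero, and how far they can exceed this size.

If $g$ is a Hecke eigenform with Shimura lift $f$, then by Waldspurger's formula \cite{W,KZ} both questions concern the central values $L(\frac12,f\otimes\chi_D)$. In this case Ono and Skinner \cite{OS} found $\gg X/\log X$ non-zero values with $|D|\le X$, and the second moment of Li \cite{Li} leads to a bound of the same order. More is known when there is additional algebraic structure. Congruences give a positive proportion for certain eigenforms \cite{K2}, and for elliptic curves a proof of Goldfeld's conjecture has been announced \cite{OA}.

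For a general $g$, Saha \cite{Sa} proved that $c(|D|)\neq0$ infinitely often. Gun, Kohnen and Soundararajan \cite{GKS} then used the resonance method of \cite{S2} to find $X^{1-\epsilon}$ discriminants of size $X$ with
\begin{equation}\label{1.2}
|c(|D|)|\ge |D|^{\frac k2-\frac14}\exp\Big(\kappa\frac{\sqrt{\log|D|}}{\sqrt{\log\log|D|}}\Big),
\end{equation}
where $\kappa=\frac1{82}$. J\"a\"asaari, Lester and Saha \cite{JLS} extended this work to higher level, and Das and Sarkar \cite{DS} have recently obtained $X^{1-\epsilon}$ sign changes at arbitrary level. The longest resonators that we know of for quadratic twists of a cusp form have length $X^{\frac14-\epsilon}$, and appear in the work of Hamdar and Leung \cite{HL} and of Hua \cite{Hu}. Hua's bound, which is for twists of an elliptic curve, corresponds to $\kappa=\frac12-\epsilon$. We improve both the number of non-zero coefficients and the size of the large ones.

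\begin{thm}\label{thm1}
Suppose that $g\in S_{k+\frac12}^+$ is not zero, and has the expansion \eqref{1.1}. Fix $\epsilon>0$, and let $X$ be sufficiently large. Among the fundamental discriminants $D$ with $X<(-1)^kD\le2X$:

(a) at least $X/(\log X)^{3-2\sqrt2+\epsilon}$ satisfy $c(|D|)\ne0$, and indeed $|c(|D|)|\ge|D|^{\frac k2-\frac14}$;

(b) at least $X\exp(-C\log X/\log\log X)$, where $C=C(g,\epsilon)$, satisfy
$$
|c(|D|)|\ge |D|^{\frac k2-\frac14}\exp\Big(\Big(\frac1{\sqrt2}-\epsilon\Big)\frac{\sqrt{\log|D|}}{\sqrt{\log\log|D|}}\Big).
$$
\end{thm}

Here $3-2\sqrt2=0.1715\ldots$. Both parts appear to be new even for an arbitrary eigenform. In that case (b) produces values $L(\frac12,f\otimes\chi_D)\ge\exp((\sqrt2-\epsilon)\sqrt{\log X/\log\log X})$.

Part (a) is the endpoint of a more precise result. Keating and Snaith conjectured that $\log L(\frac12,f\otimes\chi_D)$ is approximately normal, with mean $-\frac12\log\log X$ and variance $\log\log X$, and Radziwi{\l}{\l} and Soundararajan \cite{RS} proved upper bounds in this direction. In a range of large deviations we obtain the predicted exponent from both sides.

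\begin{thm}\label{thm2}
Let $g$ be as above, and fix $a$ with $2-\sqrt2\le a\le2$. The number of fundamental discriminants $D$ with $8\mid D$, $X<(-1)^kD\le2X$ and
$$
|c(|D|)|\ge|D|^{\frac k2-\frac14}(\log X)^{\frac a2-\frac14}
$$
equals $X(\log X)^{-a^2/2+o(1)}$ as $X\to\infty$.
\end{thm}

As in \cite{GKS}, we handle a general $g$ by making one central value large while the others remain small. There are two new inputs. The first is an asymptotic formula for the first moment of $L(\frac12,f\otimes\chi_D)$ against a Dirichlet polynomial of length $X^{1-\epsilon}$, which permits a resonator of length $X^{\frac12-\epsilon}$. To prove it we keep the polynomial intact through Poisson summation, and apply Heath-Brown's large sieve \cite{HB} to the dual sum. The second is a substitute for the twisted second moment, which is not known in this family. We cut the approximate functional equation into boundedly many pieces according to the size of $\log(X/n)$, and twist each piece only by those primes for which it leaves room. This rests on Li's inequality \cite{Li} and on the analysis of Soundararajan and Young \cite{SY}. We use truncated exponentials as in \cite{RS}, and we restrict a sum over primes at several scales, as in work on large deviations of $\zeta(s)$ such as \cite{AB}.

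Neither part of Theorem \ref{thm1} should be the whole truth. One expects that $c(|D|)\neq0$ for almost all $D$, and we do not reach a positive proportion. The obstacle is the last piece of the approximate functional equation, which leaves no room for a twist. In (b), the conjectures of \cite{FGH} suggest an exponent of order $\sqrt{\log|D|\log\log|D|}$. We improve the constant in \eqref{1.2} but not the order of the exponent. In particular we do not gain the factor $\sqrt{\log\log\log|D|}$ that Bondarenko and Seip \cite{BS} obtained for $\zeta(s)$.

\section{Notation and review}

We write $\LL=\log\log X$, and $\tau(n)$ for the divisor function. Implied constants may depend on $g$, on $\epsilon$, and on any parameter described as fixed. The values of $\epsilon$ and $C$ may change from line to line.

\subsection{Eigenforms and central values}
Choose a Hecke eigenbasis $g_1,\dots,g_r$ of $S_{k+\frac12}^+$, numbered so that $g_1$ occurs in $g$ with a non-zero coefficient. The Shimura lifts $f_1,\dots,f_r$ are distinct normalized eigenforms of weight $2k$ and level one \cite{K1}. Write their Hecke eigenvalues as $\lambda_\nu(n)n^{k-\frac12}$, so that $\lambda_\nu(n)$ is real and $|\lambda_\nu(n)|\le\tau(n)$. Rankin--Selberg theory gives
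\begin{equation}\label{RS}
\sum_{p\le x}\lambda_1(p)\lambda_\nu(p)\log p=(\mathbf 1_{\nu=1}+o(1))x.
\end{equation}
The function $L(s,\sym^2f_\nu)$ is entire, of polynomial growth in vertical strips, and positive at $s=1$.

Let $\chi_D=(\frac D\cdot)$ be the Kronecker symbol. For a fundamental discriminant $D$ (we allow $D=1$) put $L(s,f_\nu\otimes\chi_D)=\sum_n\lambda_\nu(n)\chi_D(n)n^{-s}$, and abbreviate the value at $s=\frac12$ to $L_\nu(D)$. Suppose that $(-1)^kD>0$. Then
\begin{equation}\label{AFE}
L_\nu(D)=2\sum_{n=1}^\infty\frac{\lambda_\nu(n)\chi_D(n)}{\sqrt n}W\Big(\frac n{|D|}\Big),
\end{equation}
where
$$
W(x)=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(k+s)}{\Gamma(k)}(2\pi x)^{-s}\frac{ds}s=\frac1{\Gamma(k)}\int_{2\pi x}^\infty t^{k-1}e^{-t}\,dt.
$$
By \cite{KZ}, the squared modulus of the $|D|$-th coefficient of $g_\nu$ is a positive constant times $|D|^{k-\frac12}L_\nu(D)$. Hence $L_\nu(D)\ge0$, and by Cauchy--Schwarz there is a constant $A=A(g)>0$ such that
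\begin{equation}\label{compare}
\frac1A\Big(L_1(D)-A\sum_{\nu=2}^rL_\nu(D)\Big)\le\frac{|c(|D|)|^2}{|D|^{k-\frac12}}\le A\sum_{\nu=1}^rL_\nu(D).
\end{equation}
We work with the family $\F$ of discriminants $D=8d$, where $d$ is odd and square-free and $(-1)^kd>0$. We write $\F(X)$ for the set of $D\in\F$ with $X<|D|\le2X$.

\subsection{Mean square estimates}
Heath-Brown's large sieve \cite[Theorem 1]{HB} states that, for complex numbers $a_u$ supported on odd square-free integers,
\begin{equation}\label{HB}
\sum_{0<|h|\le H}\mu^2(|h|)\Big|\sum_{u\le U}a_u\Big(\frac hu\Big)\Big|^2\ll(HU)^\epsilon(H+U)\sum_{u\le U}|a_u|^2.
\end{equation}
(Even and negative $h$ are included by absorbing a character modulo $8$ into $a_u$.)

Let $f$ be one of the $f_\nu$, with eigenvalues $\lambda(n)$, and let $\sum^\flat$ denote a sum over fundamental discriminants. Li \cite[Proposition 3.2]{Li} proved that, for $H,N\ge1$ and real $t$,
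\begin{equation}\label{Li}
\sideset{}{^\flat}\sum_{H\le|D|<2H}\Big|\sum_n\frac{\lambda(n)\chi_D(n)}{n^{\frac12+it}}G\Big(\frac nN\Big)\Big|^2\ll(1+|t|)^2\Big(H+N\log\Big(2+\frac NH\Big)\Big).
\end{equation}
Here $G$ is a certain fixed smooth function, supported in $[\frac34,2]$, with $\sum_{i\ge0}G(x/2^i)=1$ for $x\ge1$.

Suppose that $U_D$ are smooth functions such that, for $N=1,2,4,\dots$, one has $|x^iU_D^{(i)}(x)|\le\theta_N$ when $N/2\le x\le4N$ and $0\le i\le3$. If $\psi$ is a fixed smooth function supported in $[\frac12,4]$ and equal to $1$ on $[\frac34,2]$, then the Mellin transform of $U_D(Nx)\psi(x)$ at $it'$ is $\ll\theta_N(1+|t'|)^{-3}$. So Mellin inversion, Minkowski's inequality and \eqref{Li} give
\begin{equation}\label{Li2}
\Big(\sideset{}{^\flat}\sum_{H\le|D|<2H}\Big|\sum_n\frac{\lambda(n)\chi_D(n)}{n^{\frac12+it}}U_D(n)\Big|^2\Big)^{\frac12}\ll(1+|t|)\sqrt H\sum_N\theta_N\Big(1+\frac NH\Big).
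\end{equation}
In the approximate functional equation at $\frac12+it$ (see \cite[Theorem 5.3 and Proposition 5.4]{IK}) we may take $\theta_N\ll(1+N/(H(1+|t|)))^{-2}$. It follows that
\begin{equation}\label{second}
\sideset{}{^\flat}\sum_{|D|\le H}|L(s,f\otimes\chi_D)|^2\ll|s|^4H(\log2H)^2
\end{equation}
on the line $\Re s=\frac12$, and hence for all $\Re s\ge\frac12$ by duality and the Phragm\'en--Lindel\"of principle.

\subsection{Poisson summation}
For a Schwartz function $\Psi$ put $\check\Psi(y)=\int\Psi(x)(\cos2\pi xy+\sin2\pi xy)\,dx$. By \cite[Lemmas 2.3 and 2.6]{S1} (see also \cite[\S2]{Li}), for odd $n\ge1$ and $Q>0$ we have
\begin{equation}\label{Poisson}
\sum_{d\text{ odd}}\chi_{8d}(n)\Psi\Big(\frac dQ\Big)=\frac Q{2\sqrt n}\sum_{h\in\mathbb Z}(-1)^h\gamma_h(n)\check\Psi\Big(\frac{hQ}{2n}\Big).
\end{equation}
The normalized Gauss sum $\gamma_h(n)$ is multiplicative in $n$. We have $\gamma_0(n)=\phi(n)/\sqrt n$ if $n$ is a square, and $\gamma_0(n)=0$ otherwise. If $h\ne0$ and $p^\alpha\|h$, then
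\begin{equation}\label{Gauss}
\gamma_h(p^\beta)=\begin{cases}
\phi(p^\beta)p^{-\beta/2}&\text{if $\beta\le\alpha$ is even},\\
-p^{(\alpha-1)/2}&\text{if $\beta=\alpha+1$ is even},\\
\big(\frac{hp^{-\alpha}}p\big)p^{\alpha/2}&\text{if $\beta=\alpha+1$ is odd},\\
0&\text{otherwise}.
\end{cases}
\end{equation}

\subsection{Dirichlet polynomials and random models}
By a Dirichlet polynomial of length $M$ we mean an expression
$$
F=\sum_{\substack{m\le M\\ m\text{ odd}}}\rho(m)\X(m),
$$
in which $\X$ stands for a completely multiplicative function. Its value at $\X=\chi_D$ is written $F(D)$. This makes sense for $D=8d$ with any odd $d$. We use the norm
$$
\|F\|=\sum_v\Big(\sum_u\mu^2(u)|\rho(uv^2)|^2\Big)^{\frac12}\le\sum_m|\rho(m)|.
$$

We define expectations $\E_0,\E_1,\dots,\E_r$ by letting the $\X(p)$, for odd primes $p$, be independent random variables with values in $\{0,\pm1\}$. For $\E_0$ the value $0$ has probability $1/p$, and the two signs are equally likely. Thus $\E_0\X(n)=\gamma_0(n)/\sqrt n$. For $\nu\ge1$ the values $0$ and $\pm1$ have probabilities proportional to
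\begin{equation}\label{model}
1\qquad\text{and}\qquad\frac p2\Big(1\mp\frac{\lambda_\nu(p)}{\sqrt p}+\frac1p\Big)^{-1}
\end{equation}
respectively. It is convenient to put $\lambda_0(p)=0$ and $L_0(D)=1$. Then for $0\le\nu\le r$ we have
\begin{equation}\label{means}
\E_\nu\X(p)=\frac{\lambda_\nu(p)}{\sqrt p}+O(p^{-\frac32}),\qquad\E_\nu\X(p)^2=1+O(p^{-1}).
\end{equation}

\section{Non-vanishing of Fourier coefficients}

This section contains the proof of Theorem \ref{thm2}. Since $2-\sqrt2>\frac12$ and $\frac12(2-\sqrt2)^2=3-2\sqrt2$, the case $a=2-\sqrt2$ gives Theorem \ref{thm1}(a). We rely on two propositions, whose proofs occupy Sections \ref{sec5} and \ref{sec6}.

\begin{prop}\label{prop1}
Fix a smooth function $\Phi$ with compact support in $(0,\infty)$. For each $1\le\nu\le r$ there is a constant $A_\nu>0$ such that, for every Dirichlet polynomial $F$ of length $M\le X$,
$$
\sum_{D\in\F}L_\nu(D)F(D)\Phi\Big(\frac{|D|}X\Big)=A_\nu X\Big(\int_0^\infty\Phi(t)\,dt\Big)\E_\nu F+O\big(X^{\frac34+\epsilon}M^{\frac14}\|F\|\big).
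$$
\end{prop}

For the second proposition, fix a large integer $J$ and put $\eta=1/J$. Constants implied in $O(\eta)$ will be absolute. For $0\le j\le J$ set
$$
T_j=(\log X)^{j\eta},\qquad y_j=\exp(T_j/\LL^3),\qquad P_j=\sum_{2<p\le y_j}\frac{\lambda_1(p)\X(p)}{\sqrt p}.
$$
Note that $P_0=0$. Fix a smooth function $\omega$ with $\omega(x)=0$ for $x\le1$ and $\omega(x)=1$ for $x\ge2$, and let $\omega_j(x)=\omega(T_j^{-1}\log(X/x))$. Define
$$
B_j=2\sum_{n\text{ odd}}\frac{\lambda_1(n)\X(n)}{\sqrt n}\big(\omega_j(n)-\omega_{j+1}(n)\big)\qquad(1\le j<J),
$$
and
$$
B_0(D)=2\sum_n\frac{\lambda_1(n)\chi_D(n)}{\sqrt n}\Big(W\Big(\frac n{|D|}\Big)-\omega_1(n)\Big).
$$
Since $\omega_J(n)=0$ for all $n\ge1$, formula \eqref{AFE} shows that
\begin{equation}\label{split}
L_1(D)=B_0(D)+B_1(D)+\dots+B_{J-1}(D)\qquad(D\in\F).
\end{equation}
Finally let $K=2\lceil\LL^2\rceil$ and $e_K(x)=\sum_{i=0}^Kx^i/i!$.

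\begin{prop}\label{prop2}
For each fixed real number $b$ and each $0\le j<J$,
$$
\sum_{D\in\F(X)}B_j(D)^2e_K(bP_j(D))\ll X(\log X)^{j\eta(\frac12(b+2)^2-1)+3\eta}.
$$
\end{prop}

We record some properties of $e_K$. The tail of the exponential series is at most $2^{-K}e^{2|x|}$ in absolute value, so
\begin{equation}\label{trunc}
|e_K(x)-e^x|\le2^{-K}(e^{2x}+e^{-2x}),
\end{equation}
and $2^{-K}$ is smaller than any fixed power of $\log X$. As $K$ is even, Taylor's theorem gives $e_K(x)\ge e^x$ for $x\le0$. Also $e_K$ increases for $x\ge0$. Thus $e_K$ is everywhere positive, and for fixed real $\theta$ we have
\begin{equation}\label{Markov}
e_K(x)\ge\tfrac12(\log X)^\theta\qquad\text{whenever }x\ge\theta\LL.
\end{equation}
For fixed $b$, the Dirichlet polynomial $e_K(bP_j)$ has length $y_j^K=\exp(o(T_j))$. Its coefficient at $m$ is either $0$ or $\prod_{p^i\|m}(b\lambda_1(p)/\sqrt p)^i/i!$, and so is bounded.

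\begin{lem}\label{lem1}
For fixed real $b$, and for $0\le j<J$ and $0\le\nu\le r$, we have
\begin{equation}\label{mgf}
\E_\nu e^{bP_j}=(\log X)^{j\eta(b\mathbf 1_{\nu=1}+b^2/2)+o(1)}
\end{equation}
and
\begin{equation}\label{short}
\sum_{D\in\F(X)}L_\nu(D)e_K(bP_j(D))\le X(\log X)^{j\eta(b\mathbf 1_{\nu=1}+b^2/2)+o(1)}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{means}, each odd prime $p\le y_j$ contributes to $\E_\nu e^{bP_j}$ the factor
$$
\exp\Big(\frac{b\lambda_1(p)\lambda_\nu(p)}p+\frac{b^2\lambda_1(p)^2}{2p}+O(p^{-\frac32})\Big).
$$
So \eqref{mgf} follows from \eqref{RS} and partial summation. By \eqref{trunc}, the same estimate holds for $\E_\nu e_K(bP_j)$. For $\nu\ge1$ we obtain \eqref{short} from Proposition \ref{prop1}, with $\Phi$ a majorant of the indicator function of $[1,2]$. For $\nu=0$ we drop the condition that $d$ be square-free. By periodicity, the sum of $\chi_{8d}(m)$ over the odd $d$ in an interval of length $X/8$ is $\frac X{16}\E_0\X(m)+O(m)$, and \eqref{short} follows again.
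\end{proof}

\subsection{The lower bound in Theorem \ref{thm2}}
Fix $a$ in the larger interval $[2-\sqrt2,3]$. Let $\G$ be the set of $D\in\F(X)$ such that
$$
|P_j(D)-aj\eta\LL|\le\eta\LL\qquad\text{for all }0\le j<J.
$$
Write $P=P_{J-1}$, so that $P(D)=(a+O(\eta))\LL$ on $\G$. From \eqref{Markov}, and \eqref{short} with $b=a$, we obtain
\begin{equation}\label{others}
\sum_{D\in\G}L_\nu(D)\le X(\log X)^{-\frac{a^2}2+O(\eta)}\qquad(\nu=0\text{ or }2\le\nu\le r).
\end{equation}

For $\nu=1$ we need a lower bound. Consider the Dirichlet polynomial
$$
F=e_K((a-1)P)\Big(1-\sum_{j=1}^{J-1}\Big(\frac{P_j-aj\eta\LL}{\eta\LL}\Big)^2\Big),
$$
whose length and norm are at most $X^{o(1)}$. For $D\in\F(X)$ outside $\G$ we have $F(D)\le0$. On $\G$ we have $F(D)\le(\log X)^{a(a-1)+O(\eta)}$, by \eqref{trunc}.

In computing $\E_1F$ we may replace $e_K$ by the exponential. Indeed \eqref{trunc}, \eqref{mgf} and Cauchy--Schwarz bound the resulting error by $2^{-K}(\log X)^{O(1)}$. Now weight the measure defining $\E_1$ by $e^{(a-1)P}$, and normalize it to have mass one. The $\X(p)$ remain independent, and by \eqref{means} they have mean $a\lambda_1(p)/\sqrt p+O(1/p)$ for $p\le y_{J-1}$. Under this measure $P_j$ therefore has mean $(aj\eta+o(1))\LL$ and variance $O(\LL)$, and so the sum over $j$ in $F$ has mean $o(1)$. Hence, by \eqref{mgf},
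$$
\E_1F=(1+o(1))\E_1e^{(a-1)P}=(\log X)^{\frac12(a^2-1)+O(\eta)}.
$$
Apply Proposition \ref{prop1} with a non-zero $\Phi$ supported in $(1,2)$ and satisfying $0\le\Phi\le1$. We conclude that
\begin{equation}\label{firstG}
\sum_{D\in\G}L_1(D)\ge X(\log X)^{\frac12(a^2-1)-a(a-1)+O(\eta)}=X(\log X)^{a-\frac12-\frac{a^2}2+O(\eta)}.
\end{equation}

Next we bound the second moment over $\G$. On $\G$ we have $(a-2)P_j(D)\ge(a(a-2)j\eta-2\eta)\LL$. So \eqref{Markov}, and Proposition \ref{prop2} with $b=a-2$, give
$$
\sum_{D\in\G}B_j(D)^2\le X(\log X)^{j\eta(a(2-a)+\frac{a^2}2-1)+O(\eta)}=X(\log X)^{j\eta(2a-1-\frac{a^2}2)+O(\eta)}.
$$
The quantity $2a-1-\frac{a^2}2$ is non-negative exactly when $|a-2|\le\sqrt2$, which holds in our range. This is where the number $2-\sqrt2$ comes from. From \eqref{split} we deduce that
\begin{equation}\label{secondG}
\sum_{D\in\G}L_1(D)^2\le X(\log X)^{2a-1-\frac{a^2}2+O(\eta)}.
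\end{equation}

Let $\mathcal S$ be the set of $D\in\G$ with
$$
L_1(D)>A\sum_{\nu=2}^rL_\nu(D)+(\log X)^{a-\frac12-\sqrt\eta}.
$$
Since $a-\frac12\ge\frac32-\sqrt2>0$, the bound \eqref{others} shows, for small $\eta$, that $\G\setminus\mathcal S$ contributes less than half of the sum in \eqref{firstG}. By Cauchy--Schwarz and \eqref{secondG},
$$
|\mathcal S|\ge\Big(\sum_{D\in\mathcal S}L_1(D)\Big)^2\Big(\sum_{D\in\G}L_1(D)^2\Big)^{-1}\ge X(\log X)^{-\frac{a^2}2+O(\eta)}.
$$
Given $a\in[2-\sqrt2,2]$, we use this with $a+2\sqrt\eta$ in place of $a$. By \eqref{compare}, every $D\in\mathcal S$ is then counted in Theorem \ref{thm2}. As $\eta$ may be taken arbitrarily small, the lower bound follows.

\subsection{The upper bound in Theorem \ref{thm2}}
By \eqref{compare}, it suffices to bound, for each $\nu\geq 1$, the number of $D\in\F(X)$ with $L_\nu(D)\ge(rA)^{-1}(\log X)^{a-\frac12}$. The numbering of the eigenforms plays no part here, so we take $\nu=1$.

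Suppose first that $a\le1$, where the argument is that of \cite{RS}. By \eqref{Markov} and \eqref{short}, at most $X(\log X)^{-a^2/2+O(\eta)}$ discriminants have $P(D)\ge a\LL$. The others satisfy $(a-1)P(D)\ge a(a-1)\LL$. By \eqref{short} with $\nu=1$ and $b=a-1$, the number of these for which $L_1(D)$ is large is at most
$$
X(\log X)^{\frac12-a-a(a-1)+\frac12(a^2-1)+O(\eta)}=X(\log X)^{-\frac{a^2}2+O(\eta)}.
$$

Now suppose that $1\le a\le2$. By \eqref{split} we have $|B_j(D)|\gg(\log X)^{a-\frac12}$ for some $j$. Put $\theta=\frac a2(1+j\eta)$. By \eqref{short} with $\nu=0$ and $b=a$, at most $X(\log X)^{-a^2/2+o(1)}$ discriminants have $P_j(D)\ge\theta\LL$. By \eqref{Markov}, and Proposition \ref{prop2} with $b=a-2$, the number of other discriminants for which $|B_j(D)|$ is large is
$$
\ll X(\log X)^{1-2a+(2-a)\theta+j\eta(\frac{a^2}2-1)+3\eta}=X(\log X)^{-\frac{a^2}2-(1-j\eta)(a-1)+3\eta}.
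$$
Summing over $j$ and taking $\eta$ small finishes the proof of Theorem \ref{thm2}.

\section{Large values of Fourier coefficients}

In view of \eqref{compare}, part (b) of Theorem \ref{thm1} is a consequence of the following statement about central values.

\begin{thm}\label{thm3}
Fix $A>0$ and $\epsilon>0$. For large $X$, at least $X\exp(-O(\log X/\log\log X))$ discriminants $D\in\F(X)$ satisfy
$$
L_1(D)>A\sum_{\nu=2}^rL_\nu(D)+\exp\Big((\sqrt2-\epsilon)\frac{\sqrt{\log X}}{\sqrt{\log\log X}}\Big).
$$
\end{thm}

We use the resonator coefficients of \cite{S2,GKS}. Our resonator is too long for its sixth moment to be computed as in \cite{GKS}, and so we build it as a product of short factors. Fix a large integer $J$, and put
$$
N=X^{\frac1{2J+3}},\qquad\Lambda=\sqrt{J\LL\log N},\qquad\mathcal H=\sqrt{\frac{\log X}{\LL}},\qquad\kappa_J=2\Big(1-\frac1J\Big)\sqrt{\frac J{2J+3}}.
$$
Note that $\kappa_J\to\sqrt2$ as $J\to\infty$. Let $\mathcal P$ be the set of primes in $[\Lambda^2,\Lambda^{2J}]$. Let $\xi$ be the multiplicative function, supported on square-free products of these primes, with
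$$
\xi(p)=\frac{\Lambda\lambda_1(p)}{\sqrt p\log p}\qquad(p\in\mathcal P).
$$
Thus $|\xi(p)|\le2/\log p$. Since $\log\Lambda^2\sim\LL$, partial summation and \eqref{RS} give
\begin{equation}\label{xi1}
\sum_{p\in\mathcal P}\xi(p)^2\log p\sim(J-1)\log N,\qquad2\sum_{p\in\mathcal P}\frac{\xi(p)\lambda_\nu(p)}{\sqrt p}=(\kappa_J\mathbf 1_{\nu=1}+o(1))\mathcal H,
\end{equation}
and also
\begin{equation}\label{xi2}
\sum_{p\in\mathcal P}\xi(p)^2\ll\mathcal H^2,\qquad\sum_{p\in\mathcal P}\frac{|\xi(p)|}{\sqrt p}\ll\mathcal H.
\end{equation}
Each term $\xi(p)^2\log p$ is $o(1)$. We may therefore partition $\mathcal P$ into sets $\mathcal P_1,\dots,\mathcal P_J$ with
\begin{equation}\label{xi3}
\sum_{p\in\mathcal P_i}\xi(p)^2\log p\sim\Big(1-\frac1J\Big)\log N.
\end{equation}
Define
$$
R_i=\sum_{\substack{n\le N\\p\mid n\Rightarrow p\in\mathcal P_i}}\xi(n)\X(n),\qquad R=\prod_{i=1}^JR_i,\qquad\mathcal R_i=\prod_{p\in\mathcal P_i}(1+\xi(p)^2),\qquad\mathcal R=\prod_{i=1}^J\mathcal R_i.
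$$

\begin{lem}\label{lem2}
For $1\le\nu\le r$ and $1\le i\le J$ we have
\begin{align}
\sum_{D\in\F(X)}R(D)^2&\ll X\mathcal R,\label{R1}\\
\sum_{D\in\F(X)}L_\nu(D)R(D)^2&=X\mathcal R\exp\big((\kappa_J\mathbf 1_{\nu=1}+o(1))\mathcal H\big),\label{R2}\\
\sum_{D\in\F(X)}L_1(D)R_i(D)^{2J+2}&\le X\exp(O(\mathcal H^2)).\label{R3}
\end{align}
\end{lem}

\begin{proof}
As a function of $D$, the resonator $R(D)$ is a linear combination of the distinct primitive characters $(\frac\cdot n)$, with $n\le N^J\le\sqrt X$ odd and square-free. The squares of its coefficients sum to at most $\mathcal R$. So \eqref{R1} follows from the dual form of the classical large sieve \cite[Theorem 7.13]{IK}.

Both $R^2$ and $R_i^{2J+2}$ have length at most $X/N$. Their coefficients are bounded in absolute value by those of $\prod_{p\in\mathcal P}(1+|\xi(p)|\X(p))^{2J+2}$. By multiplicativity and \eqref{xi2}, their norms are at most
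$$
\prod_{p\in\mathcal P}\big(1+O(\xi(p)^2)\big)=\exp(O(\mathcal H^2))=X^{o(1)}.
$$
Thus Proposition \ref{prop1} applies to both, with an error term that saves a power of $X$. We use it with smooth non-negative functions $\Phi$ lying above and below the indicator function of $(1,2]$. The same majorant for the coefficients, together with \eqref{means}, gives
$$
\E_1R_i^{2J+2}\le\prod_{p\in\mathcal P}\Big(1+O\Big(\frac{|\xi(p)|}{\sqrt p}+\xi(p)^2\Big)\Big)=\exp(O(\mathcal H^2)),
$$
and \eqref{R3} follows.

It remains to evaluate $\E_\nu R^2$, which by independence equals $\prod_i\E_\nu R_i^2$. Without the restriction $n\le N$, the value of $\E_\nu R_i^2$ would be
\begin{equation}\label{complete}
\prod_{p\in\mathcal P_i}\E_\nu(1+\xi(p)\X(p))^2=\mathcal R_i\exp\Big(2\sum_{p\in\mathcal P_i}\frac{\xi(p)\lambda_\nu(p)}{\sqrt p}+o(\mathcal H)\Big),
\end{equation}
where we used \eqref{means}, \eqref{xi2} and $\xi(p)=o(1)$. We bound the omitted terms by Rankin's trick, with $\alpha=1/(4J^2\log\Lambda)$. For $p\in\mathcal P$ we have $\alpha\log p\le\frac1{2J}$, and so $p^\alpha-1\le(1+\frac1{2J})\alpha\log p$. The omitted terms therefore contribute at most
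\begin{align*}
2N^{-\alpha}\prod_{p\in\mathcal P_i}\Big(1+\xi(p)^2p^\alpha+O\Big(\frac{|\xi(p)|}{\sqrt p}\Big)\Big)
&\le\mathcal R_i\exp\Big(-\alpha\log N+\sum_{p\in\mathcal P_i}\xi(p)^2(p^\alpha-1)+O(\mathcal H)\Big)\\
&\le\mathcal R_i\exp\Big(-\frac{\alpha\log N}{2J}\Big),
\end{align*}
by \eqref{xi3} and because $\alpha\log N\asymp\mathcal H^2$. This is negligible beside \eqref{complete}, which is $\mathcal R_i\exp(O(\mathcal H))$. Multiplying over $i$ and using \eqref{xi1}, we obtain \eqref{R2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Choose $J\ge2$ with $\kappa_J>\sqrt2-\epsilon$, and let $\mathcal S$ be the set of discriminants in the theorem. By \eqref{R1} and \eqref{R2}, the discriminants outside $\mathcal S$ contribute a proportion $o(1)$ of $\sum_{D\in\F(X)}L_1(D)R(D)^2$. So by H\"older's inequality, with $J+1$ equal exponents,
$$
X\le\sum_{D\in\mathcal S}L_1(D)R(D)^2\le\Big(\sum_{D\in\mathcal S}L_1(D)\Big)^{\frac1{J+1}}\prod_{i=1}^J\Big(\sum_{D\in\F(X)}L_1(D)R_i(D)^{2J+2}\Big)^{\frac1{J+1}}.
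$$
Now \eqref{R3} gives $\sum_{D\in\mathcal S}L_1(D)\ge X\exp(-O(\mathcal H^2))$. By Cauchy--Schwarz and \eqref{second}, the same sum is $\ll(|\mathcal S|X)^{\frac12}\log X$. Hence $|\mathcal S|\ge X\exp(-O(\mathcal H^2))$, as required.
\end{proof}

\section{Proof of Proposition \ref{prop1}}\label{sec5}

Write $f=f_\nu$ and $\lambda=\lambda_\nu$. For a non-zero integer $h$ write $h=h_1h_2^2$, with $h_1$ square-free and $h_2\ge1$. Let $L(s,h_1)$ denote $L(s,f\otimes\chi_D)$, where $D\in\{h_1,4h_1\}$ is the discriminant of $\mathbb Q(\sqrt{h_1})$. We begin with the Dirichlet series that arise from \eqref{Poisson}. Part (i) of the next lemma is a variant of \cite[Lemma 3.3]{SY}, and will be used in Section \ref{sec6}. Part (ii) separates $m$ from $h$, and this is what allows us to use the large sieve.

\begin{lem}\label{lem3}
Let $h\ne0$, let $m$ be odd and positive, and let $0<\delta\le1$.

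(i) The series
$$
Z(s_1,s_2;h,m)=\sum_{n_1,n_2\text{ odd}}\frac{\lambda(n_1)\lambda(n_2)\gamma_h(n_1n_2m)}{n_1^{s_1}n_2^{s_2}}
$$
continues holomorphically to $\Re s_1,\Re s_2>\frac12$. For $\Re s_1,\Re s_2\ge\frac12+\delta$ it is
$$
\ll\delta^{-C}\tau(mh_2)^C\sqrt m\,|L(s_1,h_1)L(s_2,h_1)|.
$$

(ii) Let $(\ell,m)=1$, and write $m=uv^2$ with $u$ square-free. Then
$$
\sum_{(n,2\ell)=1}\frac{\lambda(n)\gamma_h(nm)}{n^s}=\sum_{qu'=u}\Big(\frac h{u'}\Big)Z_q(s;h,v,\ell),
$$
where $Z_q$ does not depend on $u'$ and is holomorphic for $\Re s>\frac12$. For $\Re s\ge\frac12+\delta$ we have
$$
Z_q(s;h,v,\ell)\ll\delta^{-C}\tau(\ell qvh_2)^C\frac{(q,h_2)(v,h_2)}{\sqrt q}|L(s,h_1)|.
$$
\end{lem}

\begin{proof}
Let $p$ be odd, with $p^\alpha\|h$. By \eqref{Gauss},
\begin{equation}\label{gbound}
|\gamma_h(p^\beta)|\le(p^\beta,h_2^2)^{\frac12},\qquad\text{and}\qquad\gamma_h(p^\beta)=0\quad\text{for }\beta\ge\alpha+2.
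\end{equation}
So both series converge absolutely when the real parts exceed $1$, and they have Euler products. We divide these by the Euler products of the stated $L$-functions.

Suppose that $p\nmid2mh_2$. If $p\nmid h$, the Euler factor in (i) is $1+\lambda(p)(\frac hp)(p^{-s_1}+p^{-s_2})$. If $p\|h$, it is $1+O(p^{-1-2\delta})$, and the $L$-functions have trivial factors. In both cases the quotient is $1+O(p^{-1-2\delta})$, and the product of these quotients is $\ll\delta^{-C}$. At a remaining odd prime, with $p^\beta\|m$, the bound \eqref{gbound} shows that the factor is at most $(\alpha+2)^4p^{\beta/2}$. The reciprocal Euler factors of the $L$-functions are bounded. This proves (i).

The series in (ii) is the product over $p\nmid2\ell$ of $E_p(\beta)$, where $p^\beta\|m$ and
$$
E_p(\beta)=\sum_{i\ge0}\frac{\lambda(p^i)\gamma_h(p^{i+\beta})}{p^{is}},\qquad|E_p(\beta)|\le(\alpha+2)^2(p^\beta,h_2^2)^{\frac12}.
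$$
Let $p^{t_p}\|v$. For $p\mid u$ define $E_p^*$ by $E_p(2t_p+1)=(\frac hp)E_p(2t_p)+E_p^*$. Expanding the product over $p\mid u$ gives the stated identity, with
$$
Z_q=\prod_{p\mid q}E_p^*\prod_{p\nmid2\ell q}E_p(2t_p).
$$
If $p\mid h_2$, then $|E_p^*|\le(\alpha+2)^2\sqrt p\,(p^{t_p},h_2)$. If $p\nmid h_2$, then \eqref{Gauss} gives $E_p^*=-\lambda(p)p^{-s}$ when $t_p=0$, and $E_p^*=0$ when $t_p\ge1$. The primes $p\nmid2\ell qvh_2$ are treated as in (i), and the bound for $Z_q$ follows.
\end{proof}

We turn to Proposition \ref{prop1}. Put $\sigma=(-1)^k$ and $Y=(X/M)^{\frac14}$, and extend $\Phi$ by zero to the real line. For any odd $d$, let $\mathcal A(d)$ be the right side of \eqref{AFE} with $D=8d$. The sum to be evaluated is
\begin{equation}\label{sieve}
\sum_{d\text{ odd}}\Big(\sum_{\ell^2\mid d}\mu(\ell)\Big)\mathcal A(d)F(8d)\Phi\Big(\frac{8\sigma d}X\Big).
\end{equation}

\subsection{The terms with $\ell>Y$}
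Write $d=d_1d_2^2$ with $d_1$ square-free, so that $\ell\mid d_2$ and $d_2>Y$. The series $\sum_n\lambda(n)\chi_{8d}(n)n^{-s}$ is $L(s,f\otimes\chi_{8d_1})$ with the Euler factors at $p\mid d_2$ removed. Therefore
$$
\mathcal A(d)\ll X^{\epsilon}\int_{-\infty}^\infty|L(\tfrac12+\epsilon+it,f\otimes\chi_{8d_1})|e^{-|t|}\,dt.
$$
We apply Cauchy--Schwarz in $d_1$. For $\mathcal A(d)$ we use \eqref{second}. For $F(8d)$ we write $m=uv^2$ with $u$ square-free, and use \eqref{HB} for each $v$. These terms thus contribute
\begin{equation}\label{tail}
\ll X^\epsilon\|F\|\sum_{Y<d_2\ll\sqrt X}\frac{\sqrt X}{d_2}\Big(\frac{\sqrt X}{d_2}+\sqrt M\Big)\ll X^\epsilon\Big(\frac XY+\sqrt{XM}\Big)\|F\|.
\end{equation}

\subsection{The non-zero frequencies}
For odd $\ell\le Y$ we replace $d$ by $\ell^2d$, and apply \eqref{Poisson} with $Q=X/(8\ell^2)$. The coefficient of $\mu(\ell)$ in \eqref{sieve} becomes
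\begin{equation}\label{dual}
Q\sum_{h\in\mathbb Z}(-1)^h\sum_{(m,\ell)=1}\frac{\rho(m)}{\sqrt m}\sum_{(n,2\ell)=1}\frac{\lambda(n)\gamma_h(nm)}n\Omega\Big(\frac nX,\frac{hQ}{2nm}\Big),
\end{equation}
where
$$
\Omega(x,y)=\int_{-\infty}^\infty\Phi(\sigma t)W\Big(\frac x{|t|}\Big)(\cos2\pi ty+\sin2\pi ty)\,dt.
$$
Integration by parts gives $(x\partial_x)^i(y\partial_y)^j\Omega\ll(1+x)^{-B}(1+|y|)^{-B}$ for all fixed $i$, $j$ and $B$. Hence the double Mellin transforms $\widetilde\Omega_\pm(s,w)$ of $\Omega(x,\pm y)$ are holomorphic for $\Re s,\Re w>0$, and decay rapidly in both variables on vertical lines.

Let $H$ be a power of $2$. The terms of \eqref{dual} with $H\le\pm h<2H$ equal
\begin{equation}\label{dualH}
\frac Q{(2\pi i)^2}\iint\widetilde\Omega_\pm(s,w)X^s\Big(\frac2Q\Big)^w\sum_{H\le\pm h<2H}\frac{(-1)^h}{|h|^w}S_h(s,w)\,ds\,dw,
\end{equation}
where
$$
S_h(s,w)=\sum_{(m,\ell)=1}\rho(m)m^{w-\frac12}\sum_{(n,2\ell)=1}\frac{\lambda(n)\gamma_h(nm)}{n^{1+s-w}}.
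$$
Initially $\Re s>\Re w>0$, but Lemma \ref{lem3} lets us move to any lines with $\Re s>0$, $\Re w\ge\frac12$ and $\Re(1+s-w)=\frac12+\epsilon$. On such lines, part (ii) of the lemma bounds $\sum_{|h|<2H}|S_h(s,w)|$ (with $h\ne0$) by a constant times
$$
(XH)^\epsilon\sum_v\sum_{q\le M}\frac{\mu^2(q)}{\sqrt q}\sum_{h_2\le\sqrt{2H}}(q,h_2)(v,h_2)\sum_{|h_1|\le2H/h_2^2}|L(1+s-w,h_1)|\Big|\sum_{u'\le M/v^2}a_{u'}\Big(\frac{h_1}{u'}\Big)\Big|.
$$
Here the numbers $a_{u'}$ do not depend on $h_1$, and $|a_{u'}|\le M^{\Re w-\frac12}\mu^2(qu')|\rho(qu'v^2)|$. By Cauchy--Schwarz, \eqref{second} and \eqref{HB}, the sum over $h_1$ is
$$
\ll|1+s-w|^2(XH)^\epsilon M^{\Re w-\frac12}\frac{\sqrt H}{h_2}\Big(\frac{\sqrt H}{h_2}+\frac{\sqrt M}v\Big)\Big(\sum_{u\equiv0\,(q)}\mu^2(u)|\rho(uv^2)|^2\Big)^{\frac12}.
$$
Now use $(v,h_2)\le\min(v,h_2)$ and $\sum_{h_2\le\sqrt{2H}}(q,h_2)/h_2\ll\tau(q)\log2H$. Then apply Cauchy--Schwarz in $q$, which costs only a logarithm and a divisor function. We arrive at
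$$
\sum_{0<|h|<2H}|S_h(s,w)|\ll|1+s-w|^2(XH)^\epsilon M^{\Re w-\frac12}\big(H+\sqrt{HM}\big)\|F\|.
$$

If $H\le M$, we take $(\Re s,\Re w)=(\epsilon,\frac12)$, and \eqref{dualH} is $\ll X^{3\epsilon}\sqrt{XM}\|F\|$. If $H>M$, we take $(\Re s,\Re w)=(\frac12+3\epsilon,1+2\epsilon)$, and \eqref{dualH} is $\ll X^{6\epsilon}H^{-\epsilon}\sqrt{XM}\|F\|$. Summing over $H$ and $\ell$, we find that the non-zero frequencies contribute
\begin{equation}\label{nonzero}
\ll X^\epsilon Y\sqrt{XM}\,\|F\|.
\end{equation}

\subsection{The main term}
When $h=0$, only those $n$ for which $nm$ is a square contribute to \eqref{dual}. If $m=uv^2$, then $n$ is $u$ times a square. So the term $h=0$ is
$$
\ll QX^\epsilon\sum_{u,v}\mu^2(u)\frac{|\rho(uv^2)|}{\sqrt u}\ll QX^\epsilon\|F\|,
$$
and we may extend the sum to all odd $\ell$ with an error $O(X^{1+\epsilon}\|F\|/Y)$. Since $\sum_{(\ell,2nm)=1}\mu(\ell)\ell^{-2}=\frac8{\pi^2}\prod_{p\mid nm}(1-p^{-2})^{-1}$, the result is
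\begin{equation}\label{main}
\frac X{\pi^2}\sum_m\rho(m)\frac1{2\pi i}\int_{(1)}\Big(\int_0^\infty\Phi(t)t^s\,dt\Big)\Big(\frac X{2\pi}\Big)^s\frac{\Gamma(k+s)}{\Gamma(k)}\mathcal M(s;m)\frac{ds}s,
\end{equation}
where
$$
\mathcal M(s;m)=\sum_{\substack{n\text{ odd}\\nm=\square}}\frac{\lambda(n)}{n^{\frac12+s}}\prod_{p\mid nm}\frac p{p+1}.
$$
At an odd prime with $p^\beta\|m$, the Euler factor of $\mathcal M(s;m)$ is
\begin{equation}\label{local}
\frac1{p+1}\Big(\mathbf 1_{\beta=0}+\frac p2\sum_\pm(\pm1)^\beta\Big(1\mp\frac{\lambda(p)}{p^{\frac12+s}}+\frac1{p^{1+2s}}\Big)^{-1}\Big).
\end{equation}
Let $\Re s\ge-\frac14+\epsilon$. The factor \eqref{local} is $1+\lambda(p^2)p^{-1-2s}+O(p^{-1-\epsilon})$ if $\beta=0$. It is $O(p^{-\frac14})$ if $\beta$ is odd, and it is $O(1)$ in all cases. So $\mathcal M(s;m)$ is $L(1+2s,\sym^2f)$ times a holomorphic function of size $O(m^\epsilon u^{-\frac14})$. Moving the contour in \eqref{main} to $\Re s=-\frac14+\epsilon$ leaves an integral which is
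$$
\ll X^{\frac34+\epsilon}\sum_{u,v}\mu^2(u)|\rho(uv^2)|u^{-\frac14}\ll X^{\frac34+\epsilon}M^{\frac14}\|F\|.
$$
Comparing \eqref{local} with \eqref{model}, we see that $\mathcal M(0;m)=\mathcal M(0;1)\E_\nu\X(m)$. Moreover $\mathcal M(0;1)$ is $L(1,\sym^2f)$ times an absolutely convergent product of positive factors, and so is positive. The residue at $s=0$ is thus the main term of the proposition, with $A_\nu=\mathcal M(0;1)/\pi^2$. By our choice of $Y$, the bounds \eqref{tail} and \eqref{nonzero} are $O(X^{\frac34+\epsilon}M^{\frac14}\|F\|)$, and Proposition \ref{prop1} is proved.

\section{Proof of Proposition \ref{prop2}}\label{sec6}

Here $f=f_1$ and $\lambda=\lambda_1$. Suppose first that $j=0$, so that $e_K(bP_0)=1$. We apply \eqref{Li2} with $H\asymp X$, $t=0$ and $U_D(x)=W(x/|D|)-\omega_1(x)$. We may take $\theta_N\ll N/X$ when $4N\le Xe^{-2T_1}$, and $\theta_N\ll(X/N)^2$ when $N\ge2X$. For the $O(T_1)$ remaining values of $N$ we take $\theta_N\ll1$. Hence
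$$
\sum_{D\in\F(X)}B_0(D)^2\ll XT_1^2=X(\log X)^{2\eta}.
$$

Now let $1\le j<J$, and put $\delta=1/\log X$. The function $V=\omega_j-\omega_{j+1}$ is supported in $[Xe^{-2T_{j+1}},Xe^{-T_j}]$. Integrating by parts in the variable $\log x$, we find that its Mellin transform satisfies
\begin{equation}\label{Vbound}
\widetilde V(s)\ll(Xe^{-T_j})^{\Re s}\,T_{j+1}(1+T_j|s|)^{-B}\qquad(\Re s\ge0)
\end{equation}
for every fixed $B$. By positivity, the sum in the proposition is
$$
\ll\sum_{d\text{ odd}}B_j(8d)^2e_K(bP_j(8d))e^{-\pi d^2/X^2}.
$$
Write $e_K(bP_j)=\sum_{m\le y_j^K}\rho(m)\X(m)$, and recall that $\rho(m)\ll1$. By \eqref{Poisson}, the last sum equals $\frac X2\E_0(B_j^2e_K(bP_j))+\mathcal O$, where
$$
\mathcal O=2X\sum_m\frac{\rho(m)}{\sqrt m}\sum_{h\ne0}(-1)^h\sum_{n_1,n_2\text{ odd}}\frac{\lambda(n_1)\lambda(n_2)\gamma_h(n_1n_2m)}{n_1n_2}V(n_1)V(n_2)e^{-\pi(hX/2n_1n_2m)^2}.
$$

\subsection{The off-diagonal terms}
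By Mellin inversion, the inner sum over $n_1$ and $n_2$ equals
$$
\frac1{2(2\pi i)^3}\iiint\widetilde V(s_1)\widetilde V(s_2)\Gamma\Big(\frac w2\Big)\Big(\frac{2m}{\sqrt\pi|h|X}\Big)^wZ(1+s_1-w,1+s_2-w;h,m)\,ds_1\,ds_2\,dw.
$$
By Lemma \ref{lem3}(i) we may take $\Re w=1+\delta$ and $\Re s_1=\Re s_2=\frac12+2\delta$. The bound in that lemma, together with \eqref{second} and the convergence of $\sum\tau(h_2)^Ch_2^{-2}$, gives
$$
\sum_{h\ne0}\frac{|Z(1+s_1-w,1+s_2-w;h,m)|}{|h|^{1+\delta}}\ll(\log X)^Cm\,|1+s_1-w|^2|1+s_2-w|^2.
$$
Using \eqref{Vbound}, we obtain
$$
\mathcal O\ll Xe^{-T_j}(\log X)^Cy_j^{3K}\ll Xe^{-T_j/2},
$$
since $y_j^K=\exp(o(T_j))$ and $T_j\ge(\log X)^\eta$. This is smaller than $X$ times any fixed power of $\log X$.

\subsection{The diagonal terms}
By \eqref{trunc}, it remains to prove that for every fixed real $b$,
\begin{equation}\label{diag}
\E_0\big(B_j^2e^{bP_j}\big)\ll(\log X)^{j\eta(1+2b+\frac{b^2}2)+3\eta}.
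\end{equation}
The left side equals
\begin{equation}\label{diag2}
\frac4{(2\pi i)^2}\int_{(\delta)}\int_{(\delta)}\widetilde V(s_1)\widetilde V(s_2)\mathcal E(s_1,s_2)\,ds_1\,ds_2,
\end{equation}
where
$$
\mathcal E(s_1,s_2)=\sum_{n_1,n_2\text{ odd}}\frac{\lambda(n_1)\lambda(n_2)}{n_1^{\frac12+s_1}n_2^{\frac12+s_2}}\E_0\big(\X(n_1n_2)e^{bP_j}\big).
$$
This series converges absolutely for $\Re s_1,\Re s_2>0$, and by independence it has an Euler product. Put $b_p=b$ for $p\le y_j$, and $b_p=0$ otherwise. The factor at an odd prime $p$ is
$$
1+\frac{\lambda(p^2)}p\Big(\frac1{p^{2s_1}}+\frac1{p^{2s_2}}\Big)+\frac{\lambda(p)^2}p\Big(\frac1{p^{s_1+s_2}}+\frac{b_p}{p^{s_1}}+\frac{b_p}{p^{s_2}}+\frac{b_p^2}2\Big)+O(p^{-\frac32}).
$$
Since $\lambda(p)^2=1+\lambda(p^2)$, it follows that
\begin{multline*}
\mathcal E(s_1,s_2)\ll\big|\zeta(1+s_1+s_2)L(1+s_1+s_2,\sym^2f)L(1+2s_1,\sym^2f)L(1+2s_2,\sym^2f)\big|\\
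\times\exp\Big(\Re\sum_{p\le y_j}\frac{\lambda(p)^2}p\Big(\frac b{p^{s_1}}+\frac b{p^{s_2}}+\frac{b^2}2\Big)\Big).
\end{multline*}
For $\Re s\ge0$ we have $|p^{-s}-1|\le\min(2,|s|\log p)$. Hence
$$
\sum_{p\le y_j}\frac{\lambda(p)^2}{p^{1+s}}=\sum_{p\le y_j}\frac{\lambda(p)^2}p+O\big(\log(2+T_j|s|)\big),
$$
and the sum on the right is $(j\eta+o(1))\LL$ by \eqref{RS}. The symmetric square factors and $s\zeta(1+s)$ grow at most polynomially. On the lines of integration we therefore have
$$
\mathcal E(s_1,s_2)\ll T_j^{2b+\frac{b^2}2+o(1)}\,\frac{(1+T_j|s_1|)^C(1+T_j|s_2|)^C}{|s_1+s_2|}.
$$
Insert this and \eqref{Vbound}, with $B=C+2$, into \eqref{diag2}. The result is
$$
\ll T_j^{2b+\frac{b^2}2+o(1)}\,T_{j+1}^2\iint\frac{dt_1\,dt_2}{(1+T_j|t_1|)^2(1+T_j|t_2|)^2(\delta+|t_1+t_2|)}\ll T_j^{2b+\frac{b^2}2+o(1)}\,\frac{T_{j+1}^2\LL}{T_j}.
$$
As $T_{j+1}=T_j(\log X)^\eta$, this gives \eqref{diag}, and Proposition \ref{prop2} is proved.

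\end{document}
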